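\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{From Newton's second law to weak solutions of Euler's equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Han-Kwan and Iacobelli derived classical solutions of the incompressible Euler equations from $N$-body Coulomb dynamics with coupling constant $N^{-\theta}$. We remove the regularity assumption on the flow, in every dimension $d\ge2$ and for all $\theta\in(1-2/d,1)$, by allowing one additional particle of vanishing mass, charge and energy. Starting from any well-prepared data for the $N$ identical particles, the monokinetic limits obtained in this way are exactly the weak solutions with constant energy. When the strain of the flow is bounded, the additional particle has no effect and may be omitted. In the plane we find a necessary and sufficient condition for the limit to be independent of the data.
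\end{abstract}

\section{Introduction and main results}

Let $N$ identical point charges move on $\T^d=\R^d/\Z^d$, $d\ge2$, following Newton's second law with repulsive Coulomb forces:
\begin{equation}\label{eq:N}
\dot x_i=v_i,\qquad \dot v_i=-\frac1{\eps^2N}\sum_{j\ne i}\na g(x_i-x_j),
\qquad\text{where } -\Delta g=\delta_0-1,\quad \int_{\T^d}g=0 .
\end{equation}
If the coupling constant is written as $N^{-\theta}$, the regime $\eps\to0$ corresponds to the supercritical mean-field scaling $\theta<1$. Building on the modulated energy methods of Brenier \cite{Br} and of Serfaty and Duerinckx \cite{Se}, Han-Kwan and Iacobelli \cite{HKI} proved that well-prepared solutions of \eqref{eq:N} converge to a given $C^{1,\alpha}$ solution of
\begin{equation}\label{eq:Euler}
\pa_tu+\dv(u\otimes u)+\na p=0,\qquad \dv u=0,
\end{equation}
provided that $\eps N^{1/(d(d+1))}\to\infty$. Rosenzweig \cite{Ro} enlarged this range to
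\begin{equation}\label{eq:range}
\eps=\eps_N\to0,\qquad \eps N^{1/d}\to\infty,
\end{equation}
up to a logarithm when $d=2$, and conjectured it to be optimal. Rosenzweig and Serfaty \cite{RS} absorbed the logarithm in the energy and treated confined Riesz gases; see the survey \cite{Ro2}.

These theorems all require a velocity field that is at least Lipschitz, and Rosenzweig \cite[Section 1.2]{Ro} asked whether weak solutions can be reached. For the quasineutral limit of the Vlasov--Poisson system, limit points are known to be dissipative solutions \cite{Br}, and Yudovich solutions were derived in \cite{BIR}. Converse statements, in which a prescribed rough flow is realized as a limit, are known when the approximations are themselves built by convex integration \cite{SW,CVWY}. That freedom is not available for a deterministic system of ordinary differential equations.

We study two questions, in the whole range \eqref{eq:range} and for arbitrary finite-energy initial velocities:
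\begin{enumerate}
\item[(i)] Which flows are \textbf{monokinetic limits}, in the sense of \cite{HKI}?
\item[(ii)] Which flows are \textbf{weak limits}, when part of the energy may pass to microscopic scales?
\end{enumerate}

\subsection{Monokinetic limits, or weak solutions with constant energy}

We allow \eqref{eq:N} to be perturbed by one more particle, labelled $0$, with the same charge-to-mass ratio as the others:
\begin{equation}\label{eq:sys}
\dot x_i=v_i,\qquad \dot v_i=-\frac1{\eps^2}\sum_{j\ne i}m_j\na g(x_i-x_j),\qquad 0\le i\le N,
\end{equation}
where $m_1=\dots=m_N=1/N$ and $0\le m_0\le 1/N$. If $m_0=0$ we discard particle $0$ and recover \eqref{eq:N}. Initial positions are distinct, so solutions are global by conservation of energy. Set
$$
\rho_N=\sum_im_i\delta_{x_i},\qquad J_N=\sum_im_iv_i\delta_{x_i},\qquad
W_N=\frac1{2\eps^2}\sum_{i\ne j}m_im_j\,g(x_i-x_j)+1_{\{d=2\}}\frac{\log N}{8\pi\eps^2N}.
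$$
The constant in $W_N$ is the renormalization used in \cite{RS}. The modulated energy relative to a continuous vector field $\varphi$ is
$$
H_N[\varphi](t)=\frac12\sum_im_i|v_i-\varphi(t,x_i)|^2+W_N(t),
$$
and $E_N=H_N[0]$ is the conserved energy.

We write $L^2_\sigma$ for the divergence-free fields in $L^2(\T^d)$, $\|\cdot\|$ for the $L^2$ norm, and $D\varphi$ for the symmetric part of $\na\varphi$. The norm $\|D\varphi\|_\infty$ is the supremum of the operator norm. A time $T>0$ is fixed, and $C_w$ denotes weak continuity in time.

The initial data are \emph{well prepared} for $u_0\in L^2_\sigma$ if $H_N[\varphi](0)\to\frac12\|u_0-\varphi\|^2$ for all continuous $\varphi$. The system \emph{converges strongly} to $u$ if
\begin{equation}\label{eq:strong}
\sup_{t\in[0,T]}\Bigl|H_N[\varphi](t)-\tfrac12\|u(t)-\varphi(t)\|^2\Bigr|\to0
\qquad\text{for all }\varphi\in C([0,T]\times\T^d;\R^d).
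\end{equation}
By Lemma~\ref{lem:coul}(a),(b) below, when $u_0$ and $u$ are continuous these conditions are equivalent to the usual ones, $H_N[u_0](0)\to0$ and $\sup_tH_N[u](t)\to0$. In general, taking $\varphi$ close to $u(t)$ in \eqref{eq:strong} shows that, for every $t$,
$$
W_N(t)\to0,\qquad \sum_im_i\delta_{(x_i(t),v_i(t))}\overset{\star}{\rightharpoonup}\dd x\otimes\delta_{v=u(t,x)} .
$$

Given data for \eqref{eq:N}, \emph{adding a negligible particle} means choosing $m_0>0$, $x_0(0)$ and $v_0(0)$, depending on $N$, so that
$$
Nm_0\to0,\qquad m_0|v_0(0)|^2\to0,\qquad I_N(0)\to0,\qquad\text{where } I_N=\frac{m_0}{\eps^2N}\sum_{j\ge1}|g(x_0-x_j)|.
$$
The data of particles $1,\dots,N$ are not altered, and well-prepared data remain well prepared.

\begin{thm}\label{thm:main}
Let $d\ge2$ and assume \eqref{eq:range}. Let $u_0\in L^2_\sigma$, and let $(x_i(0),v_i(0))_{i=1}^N$ be any data for \eqref{eq:N} that are well prepared for $u_0$. For $u\in C_w([0,T];L^2_\sigma)$ the following are equivalent:
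\begin{enumerate}
\item[(a)] $u$ is a weak solution of \eqref{eq:Euler} with initial datum $u_0$, and $\|u(t)\|=\|u_0\|$ for all $t$;
\item[(b)] one can add a negligible particle so that \eqref{eq:sys} converges strongly to $u$.
\end{enumerate}
If \textup{(a)} holds and $Du\in L^1(0,T;L^\infty)$, then strong convergence to $u$ holds for every negligible particle, and also for the system \eqref{eq:N} itself.
\end{thm}

\begin{rem}
We comment on the scope of this statement.
\begin{itemize}
\item[(i)] The last assertion contains the convergence statement of \cite[Theorem 1.1]{HKI}. Indeed, apart from the constant in $W_N$, which tends to zero in their range, their functional equals $H_N[u]-\int p\,\dd(\rho_N-1)+\frac{\eps^2}2\|\na p\|^2$. The last two terms tend to zero by Lemma~\ref{lem:coul}(b).
\item[(ii)] No regularity is required in (a). It covers, for instance, the $C^{1/3-}$ solutions of \cite{BDSV} with constant energy profile.
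\item[(iii)] Since the data of the identical particles are prescribed, and one $u_0$ may have many solutions \cite{Sz,SW}, some perturbation is unavoidable in (b). We do not prove that every $u$ as in (a) can be reached with $m_0=0$ by perturbing the data instead.
\item[(iv)] Particle $0$ is not externally driven: only its mass and initial state are chosen. Any sufficiently small mass will do, but the proof gives no explicit threshold.
\end{itemize}
\end{rem}

\subsection{Weak limits and subsolutions}

The system \emph{converges weakly} to $u\in C_w([0,T];L^2_\sigma)$ if $\sup_t|\langle J_N(t)-u(t),\varphi\rangle|\to0$ for every smooth divergence-free $\varphi$. For $c\ge1$, let $\mathcal S_c(u_0)$ be the set of $u\in C_w([0,T];L^2_\sigma)$ for which there is a weakly-$\star$ measurable family $R(t)$ of positive semidefinite matrix-valued measures such that
\begin{gather}
\langle u(t),\varphi(t)\rangle-\langle u_0,\varphi(0)\rangle=\int_0^t\bigl(\langle u,\pa_t\varphi\rangle+\langle u\otimes u+R,D\varphi\rangle\bigr)\dd s,\label{eq:sub}\\
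\tr R(t)(\T^d)\le c\,\bigl(\|u_0\|^2-\|u(t)\|^2\bigr)\quad\text{for a.e. }t.\label{eq:defect}
\end{gather}
Here \eqref{eq:sub} is required for all $t$ and all smooth divergence-free $\varphi$. With $R=0$ it is the definition of a weak solution. The set $\mathcal S_1(u_0)$ of admissible subsolutions is the Reynolds-stress formulation of admissible measure-valued solutions \cite{DM,BDS}.

\begin{thm}\label{thm:nec}
Assume \eqref{eq:range}. Every sequence of solutions of \eqref{eq:sys} that is well prepared for $u_0$ has a subsequence converging weakly to some $u\in\mathcal S_{c_d}(u_0)$, where $c_d$ depends only on $d$ and $c_2=1$. If $W_N\to0$ in $L^1(0,T)$, then $u\in\mathcal S_1(u_0)$.
\end{thm}

\begin{thm}\label{thm:suf}
Assume \eqref{eq:range}, take any data for \eqref{eq:N} that are well prepared for $u_0$, and let $u\in\mathcal S_1(u_0)$. Then one can add a negligible particle so that \eqref{eq:sys} converges weakly to $u$ and $W_N\to0$ in $L^1(0,T)$.
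\end{thm}

Thus in every dimension the weak limits with vanishing potential energy are exactly the admissible subsolutions. They include all weak solutions that dissipate energy. In the plane there are no other limits; for $d\ge3$ we do not decide whether there are. In the plane we therefore obtain the optimal hypothesis on the flow.

\begin{cor}\label{cor}
Let $d=2$ and assume \eqref{eq:range}. Let $u$ satisfy \textup{(a)}. Then all well-prepared solutions of \eqref{eq:sys} converge strongly to $u$ if and only if $\mathcal S_1(u_0)=\{u\}$. For $u_0$ in a dense $G_\delta$ subset of $L^2_\sigma$, a solution $u$ with these properties exists, and in particular it is the limit of \eqref{eq:N}.
\end{cor}

Generic uniqueness for the planar Euler equations is due to Galeati \cite{Ga}; we repeat the short Baire argument in Section~\ref{sec:main}.

The core of the paper is Theorem~\ref{thm:suf}. A light particle of energy $e$, bouncing between two heavy ones at distance $L$, pushes them apart with mean force $2e/L$. By dividing its time among many pairs it can produce any positive stress of total trace less than $2e$, and this is the constraint \eqref{eq:defect} with $c=1$. Steering slow variables by switching between fast periodic orbits is an idea from \cite{BDG}, and the shadowing of collision chains is studied in \cite{Bo}. Our degree argument is in the spirit of covering relations \cite{ZG}. Control of a particle system by a single, externally driven, particle appears in \cite{DG}. None of these results is used in the proofs.

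Theorems~\ref{thm:nec} and~\ref{thm:suf} are proved in Sections~\ref{sec:nec} and~\ref{sec:suf}. Theorem~\ref{thm:main} and the corollary are deduced in Section~\ref{sec:main}.

\subsection{On the existence of well-prepared data}\label{sec:data}

By Lemma~\ref{lem:coul}(a), random positions with $\limsup\mathbb E\,W_N\le0$ satisfy $W_N\to0$ in probability. Independent uniform positions have this property under \eqref{eq:range} when $d\ge3$, and when $d=2$ if $\eps^2N\gg\log N$.

To cover the whole range, partition $\T^d$ into sets $Q_1,\dots,Q_N$ of volume $1/N$ and diameter at most $CN^{-1/d}$, and take independent points $x_i$ uniform in $Q_i$. As $g$ has mean zero,
$$
\mathbb E\,\frac1{N^2}\sum_{i\ne j}g(x_i-x_j)=-\sum_i\iint_{Q_i\times Q_i}g(x-y)\,\dd x\,\dd y\le-1_{\{d=2\}}\frac{\log N}{4\pi N}+\frac CN,
$$
so $\mathbb E\,W_N\le C/(\eps^2N)\to0$.

Given positions with $W_N\to0$, the velocities $v_i(0)=\varphi_N(x_i(0))$ are well prepared for $u_0$ if the continuous fields $\varphi_N$ tend to $u_0$ in $L^2$ slowly enough. For continuous $u_0$ one can take $\varphi_N=u_0$.

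\section{Proof of Theorem~\ref{thm:nec}}\label{sec:nec}

For a vector field $\varphi$, put
$$
\mathcal F_N(\varphi)=-\frac1{\eps^2}\sum_{i\ne j}m_im_j\,\varphi(x_i)\cdot\na g(x_i-x_j).
$$
The next lemma is a variant of the commutator estimates of \cite{Se,Ro}; see \cite{Ro2} for related truncation arguments. We give a proof because we need unequal masses, the symmetric gradient, and the exact constant in the plane.

\begin{lem}\label{lem:coul}
Assume \eqref{eq:range} and fix $A>0$. As $N\to\infty$, uniformly over configurations with $W_N\le A$:
\begin{enumerate}
\item[(a)] $W_N\ge-o(1)$;
\item[(b)] $|\int\psi\,\dd\rho_N-\int\psi\,\dd x|\le o(1)\|\psi\|_{C^1}$;
\item[(c)] $|\mathcal F_N(\varphi)|\le C_d\|D\varphi\|_\infty W_N+o(1)\|\varphi\|_{C^2}$ if $\dv\varphi=0$, where $C_d\ge2$ and $C_2=2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h=N^{-1/d}$, so that $h=o(\eps)$. Let $G$ be the fundamental solution of $-\Delta$ in $\R^d$, and $\chi_r=r^{-d}\chi(\cdot/r)$ a smooth, radial, nonnegative mollifier supported in $B_r$. By Newton's theorem, $k_r=G-G*\chi_r*\chi_r$ is nonnegative and supported in $B_{2r}$, and $|\na k_r(x)|\le C|x|^{1-d}$. Moreover $k_r=r^{2-d}k_1(\cdot/r)$. Comparing Laplacians and means, for $r\le1/8$ we have on the torus
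$$
g=g_r+k_r-r^2\textstyle\int k_1,\qquad g_r:=g*\chi_r*\chi_r .
$$
For $r\ge h$, the self-energy $\sum_im_i^2g_r(0)$ is at most $1_{\{d=2\}}\frac{\log N}{4\pi N}+Ch^2$. Hence $\phi_r=g*\chi_r*\rho_N$ satisfies
\begin{equation}\label{eq:split}
\|\na\phi_r\|^2+\sum_{i\ne j}m_im_jk_r(x_i-x_j)\le2\eps^2W_N+Cr^2,\qquad h\le r\le1/8.
\end{equation}
Taking $r=h$ gives (a). It also gives (b), since $\mu:=\chi_h*\rho_N$ equals $1+m_0-\Delta\phi_h$.

For (c), let
$$
Q=\sum_{i\ne j}m_im_j|x_i-x_j|^{2-d}\,1_{\{|x_i-x_j|\le2h\}} .
$$
If $d\ge3$, then $k_r\ge G/2$ on $B_{2h}$ when $r$ is a large multiple of $h$. If $d=2$, then $k_\eps\ge\frac1{2\pi}\log(\eps/h)-C$ on $B_{2h}$. Thus \eqref{eq:split} gives
\begin{equation}\label{eq:Q}
Q\le C\eps^2W_N+C'h^2\quad(d\ge3),\qquad Q=o(\eps^2)\quad(d=2).
\end{equation}
Expanding the square also shows that $h^2\|\mu\|^2\le C(h^2+Q)$.

We split $-\eps^2\mathcal F_N(\varphi)$ according to $\na g=\na g_h+\na k_h$. Since $k_h$ is radial, its contribution, symmetrized in $i$ and $j$, is at most $C\|D\varphi\|_\infty Q$ in absolute value. Since $\na g_h(0)=0$, the contribution of $g_h$ is
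$$
\int\mu\,\varphi\cdot\na\phi_h-\sum_im_i\int\chi_h(y)\bigl(\varphi(x_i+y)-\varphi(x_i)\bigr)\cdot\na\phi_h(x_i+y)\,\dd y .
$$
The first integral equals $\int D\varphi:\na\phi_h\otimes\na\phi_h$. In the second term we expand $\varphi$ at $x_i$. The skew part of $\na\varphi(x_i)$ drops out, because $\chi_h(y)My$ is divergence-free for every skew matrix $M$. What remains is bounded by $Ch(\|D\varphi\|_\infty+h\|\varphi\|_{C^2})\int\mu|\na\phi_h|$. Therefore
$$
\eps^2|\mathcal F_N(\varphi)|\le\|D\varphi\|_\infty\bigl(\|\na\phi_h\|^2+CQ\bigr)+C\bigl(\|D\varphi\|_\infty+h\|\varphi\|_{C^2}\bigr)(h^2+Q)^{1/2}\|\na\phi_h\|,
$$
and (c) follows from \eqref{eq:split} and \eqref{eq:Q}.
\end{proof}

We now prove the theorem. We have $E_N\to\frac12\|u_0\|^2$, so by (a) the kinetic energy and $W_N$ are bounded, and by (b) $\rho_N\to1$ uniformly in time. Let $S_N=\sum_im_iv_i\otimes v_i\,\delta_{x_i}$. For smooth divergence-free $\varphi$,
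\begin{equation}\label{eq:mom}
\frac{\dd}{\dd t}\langle J_N,\varphi\rangle=\langle J_N,\pa_t\varphi\rangle+\langle S_N,D\varphi\rangle+\mathcal F_N(\varphi).
\end{equation}
Along a subsequence, $J_N\to J$ and $S_N\to S$ weakly-$\star$ in the dual of $L^1(0,T;C(\T^d))$, and $W_N\to\overline W\ge0$ weakly-$\star$ in $L^\infty(0,T)$. The block matrix with entries $\rho_N$, $J_N$, $S_N$ is positive semidefinite, and so is its limit. Hence $J=u\,\dd x$ with $u\in L^\infty(0,T;L^2)$, and $R_1:=S-u\otimes u\ge0$. The continuity equation gives $\dv u=0$, and conservation of energy gives
\begin{equation}\label{eq:budget}
\|u(t)\|^2+\tr R_1(t)(\T^d)+2\overline W(t)=\|u_0\|^2\quad\text{for a.e. }t.
\end{equation}
By \eqref{eq:mom} and (c), the functions $\langle J_N,\varphi\rangle$ are uniformly Lipschitz in time. So $u$ has a weakly continuous representative, $u(0)=u_0$, and the subsequence converges weakly to it.

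By \eqref{eq:mom} again, $\int_0^T\mathcal F_N(\varphi)\,\dd t$ converges to a linear form in $\varphi$, which by (c) is bounded by $C_d\int_0^T\overline W\|D\varphi\|_\infty\dd t$. By the Hahn--Banach theorem this form equals $\int_0^T\langle\Sigma,D\varphi\rangle\dd t$, for symmetric matrix-valued measures $\Sigma(t)$ of dual norm at most $C_d\overline W(t)$. The dual of the operator norm is the trace norm, so $\Sigma=\Sigma^+-\Sigma^-$ with
$$
\Sigma^\pm\ge0,\qquad \tr(\Sigma^++\Sigma^-)(\T^d)\le C_d\overline W .
$$
Set $R=R_1+\Sigma^++(\tr\Sigma^-)\Id-\Sigma^-\ge0$. Since $\tr D\varphi=0$, identity \eqref{eq:sub} holds for $t=T$, and then for every $t$ by a cutoff in time. Finally
$$
\tr R(\T^d)\le\tr R_1(\T^d)+(d-1)C_d\overline W .
$$
With \eqref{eq:budget}, this gives \eqref{eq:defect} with $c=c_d:=(d-1)C_d/2$, and with $c=1$ if $\overline W=0$. \qed

\section{Proof of Theorem~\ref{thm:suf}}\label{sec:suf}

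We first determine which forces a light particle can exert, for fixed $N$. We then show that such forces suffice to make the identical particles follow $u$.

\subsection{Forces carried by chords}

We lift the identical particles to $X=(x_1,\dots,x_N)\in(\R^d)^N$, with the $x_i$ distinct modulo $\Z^d$ and $N\ge2$. A \emph{chord} is a triple $\gamma=(i,j,k)$ with $1\le i,j\le N$, $k\in\Z^d$ and $(j,k)\ne(i,0)$. It represents the segment from $x_i$ to $x_j+k$, with length $L_\gamma(X)$ and unit direction $\nu_\gamma(X)$. Its reverse is $(j,i,-k)$. A chord is \emph{clear} if the open segment contains no point of $\{x_1,\dots,x_N\}+\Z^d$; this is an open condition on $X$. Define
$$
K(X)=\operatorname{conv}\{\na\log L_\gamma(X):\gamma\text{ a chord}\}\ \subset\ \mathcal Z:=\Bigl\{\xi\in(\R^d)^N:\sum_i\xi_i=0\Bigr\}.
$$
Any chord is cut by the particles lying on it into clear chords $\gamma_l$, and at $X$ we have $L_\gamma=\sum L_{\gamma_l}$ and $\na L_\gamma=\sum\na L_{\gamma_l}$. So $\na\log L_\gamma$ is a convex combination of the $\na\log L_{\gamma_l}$, and $K(X)$ is generated by the clear chords alone.

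\begin{lem}\label{lem:cost}
\textup{(a)} Every $\xi\in\mathcal Z$ belongs to $\bigl(8d^2\sum_i|\xi_i|\bigr)K(X)$.

\textup{(b)} Let $R$ be a smooth field of positive definite matrices on $[0,T]\times\T^d$, let $f=-\dv R$, and let $\eta>0$. Let $X(t)=X^N(t)$ be configurations whose empirical measures $\rho_N(t)$ tend weakly to $1$, uniformly in $t$. Put
$$
\xi_i=\frac1N\bigl(f(t,x_i)-\bar f(t)\bigr),\qquad\bar f=\int f\,\dd\rho_N .
$$
Then for $N$ large and all $t$, $\xi\in\bigl(\int\tr R(t)\,\dd x+\eta\bigr)K(X(t))$.
\end{lem}

\begin{proof}
(a) For $j\ge2$, the vector $\na\log L_{(1,j,k)}$ has $j$-th component $y/|y|^2$, where $y=x_j+k-x_1$. Its first component is the opposite, and the others vanish. Among the possible $y$ are the $2d$ vectors $y_0\pm d\,\mathbf e_l$, for some $y_0\in[-\frac12,\frac12]^d$. For any unit vector $\omega$, one of them satisfies $\omega\cdot y\ge\sqrt d/2$ and $|y|\le2d$. The convex hull of the vectors $y/|y|^2$ therefore contains the ball of radius $1/(8d^2)$. Summing over $j\ge2$ proves (a).

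(b) Let $\zeta$ be a smooth, even, compactly supported probability density on $\R^d$ with covariance $\Id$. Let $\zeta_{t,x}$ be its image under $R(t,x)^{1/2}$, which has covariance $R(t,x)$. For small $\delta$ set
$$
a(x,x')=\delta^{-d-2}\,\zeta_{t,(x+x')/2}\Bigl(\frac{x-x'}\delta\Bigr),\qquad
\xi'=\frac1{N^2}\sum_{\gamma=(i,j,k)}a(x_i,x_j+k)\,L_\gamma^2\,\na\log L_\gamma .
$$
The coefficients of the $\na\log L_\gamma$ are nonnegative. As $N\to\infty$ their sum tends, uniformly in $t$, to $\iint\zeta_{t,x}(y)|y|^2\dd y\,\dd x=\int\tr R$. Extending $\rho_N$ periodically, we have, uniformly in $i$ and $t$,
$$
N\xi_i'=2\int_{\R^d}a(x_i,x')(x_i-x')\,\dd\rho_N(x')=\frac2\delta\int\zeta_{t,x_i-\delta y/2}(y)\,y\,\dd y+o(1)=f(t,x_i)+O(\delta)+o(1).
$$
Also $\bar f\to0$. Apply (a) to $\xi-\xi'\in\mathcal Z$, choosing first $\delta$ small and then $N$ large.
\end{proof}

\subsection{Steering by one light particle}

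In this subsection $N$, $\eps$ and a number $E$ are fixed, and $m=m_0$ tends to zero. All symbols $o(\cdot)$ and $O(\cdot)$ refer to this limit. Let $W(X)$ be the value of $W_N$ without particle $0$, and let
$$
e=e(X,\dot X)=E-\frac1{2N}|\dot X|^2-W(X)
$$
be the energy left for particle $0$.

\begin{prop}\label{prop:steer}
Let $\bar X\in C^2([0,T];(\R^d)^N)$ be a collision-free path. Suppose that for each $t$,
$$
\tfrac1N\ddot{\bar X}+\na W(\bar X)\in a\,K(\bar X)\quad\text{for some }0\le a<2e(\bar X,\dot{\bar X}).
$$
Let $\eta>0$. For all small $m$ there is a solution of \eqref{eq:sys} with $m_0=m$ such that
$$
(X,\dot X)(0)=(\bar X,\dot{\bar X})(0),\qquad\|X-\bar X\|_{C^1([0,T])}\le\eta .
$$
Moreover, as $m\to0$, we have $\frac m2|v_0(0)|^2\to e(\bar X(0),\dot{\bar X}(0))$ and $I_N(0)+\int_0^TI_N\,\dd t\to0$.
\end{prop}

We begin with a single close encounter. Put $r=m^{1/(2d)}$.

\begin{lem}\label{lem:scat}
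Fix $C\ge1$. Let $\ddot z=-\alpha\na G(z)+F(t)$, where $C^{-1}\le\alpha\le C$ and $F$ is continuous with $|F|\le C$. Suppose that $|z(0)|=r$, that $C^{-1}\le\sqrt m\,|\dot z(0)|\le C$, and that the ray $z(0)+\R_+\dot z(0)$ meets $B_{3r/4}$. Then $z$ leaves $B_r$ transversally at a time $s=o(\sqrt m)$, with speed $(1+o(1))|\dot z(0)|$. The exit direction $\sigma=\dot z(s)/|\dot z(s)|$ satisfies
\begin{equation}\label{eq:alt}
\sigma=\frac{\dot z(0)}{|\dot z(0)|}+o(1)\qquad\text{or}\qquad z(s)=r\,(\sigma+o(1)).
\end{equation}
The first alternative holds if the ray misses $B_{r/4}$. The errors are uniform in the data.
\end{lem}

\begin{proof}
Let $\varrho=m^{1/(d-1)}=o(r)$. Outside $B_\varrho$ the acceleration is $O(1/m)$. In a time $O(r\sqrt m)$ spent there, the velocity therefore changes by $o(m^{-1/2})$, and the path stays within $o(r)$ of a straight line. This proves the lemma, with the first alternative, when $z$ does not reach $\overline B_\varrho$. That is the case in particular when the ray misses $B_{r/4}$.

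Suppose that $z$ reaches $\overline B_\varrho$. The quantity $\frac12|\dot z|^2+\alpha G(z)$ has derivative $F\cdot\dot z$. So, while $z\in B_r$ and $t\le\sqrt m$, the speed is $O(m^{-1/2})$, this quantity changes by $O(1)$, and no collision occurs. In $B_r$ we have
$$
\frac{\dd^2}{\dd t^2}\frac{|z|^2}2\ge z\cdot\ddot z\ge c|z|^{2-d}.
$$
Hence $z$ stays in $\overline B_\varrho$ during a single interval, of length $O(\varrho^{d/2})=o(\sqrt m)$. Since $G(\varrho)=o(1/m)$, it leaves $\overline B_\varrho$ with speed $(1+o(1))|\dot z(0)|$. It then moves almost in a straight line from a point at distance $o(r)$ from the origin, which gives the second alternative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer}]
\emph{Step 1: one chord at a time.} Let $\xi(t)=(\frac1N\ddot{\bar X}+\na W(\bar X))/(2e)$. By Lemma~\ref{lem:cost}(a), $0$ is interior to $K(\bar X(t))$ in $\mathcal Z$, and so by hypothesis is $\xi(t)$.

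Fix $s\in[0,T]$. Then $\xi(s)$ is interior to a simplex whose vertices are finite convex combinations of vectors $\na\log L_\gamma(\bar X(s))$ with $\gamma$ clear. Keep these combinations and replace $s$ by a nearby $t$. The chords remain clear, and the barycentric coordinates of $\xi(t)$ remain positive and continuous. We can thus divide $[0,T]$ into finitely many compact intervals, on each of which
$$
\xi(t)=\sum_\gamma\theta_\gamma(t)\,\na\log L_\gamma(\bar X(t)),\qquad\theta_\gamma\ge0,\quad\sum_\gamma\theta_\gamma=1,
$$
with continuous weights and finitely many chords, all clear throughout the interval.

Cut these intervals into short ones, and each short interval $\Delta$ into pieces of lengths $\int_\Delta\theta_\gamma$. We obtain times $0=t_0<\dots<t_{q_*}=T$ and one chord $\gamma^q$ for each piece. Let $Y$ have the initial data of $\bar X$ and solve
\begin{equation}\label{eq:Y}
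\tfrac1N\ddot Y=-\na W(Y)+2e(Y,\dot Y)\,\na\log L_{\gamma^q}(Y)\qquad\text{on }[t_{q-1},t_q].
\end{equation}
As the mesh tends to zero, $\bar X$ solves the integrated form of \eqref{eq:Y} up to a uniformly small error. By Gr\"onwall's lemma we can fix the mesh so that $\|Y-\bar X\|_{C^1}\le\eta/2$, $Y$ is collision-free, $e(Y,\dot Y)>0$, and $\gamma^q$ is clear for $Y(t)$ on $[t_{q-1},t_q]$. We then increase $t_{q_*}$ slightly, so that $t_{q_*}>T$.

\medskip
\emph{Step 2: the itinerary.} In phase $q$, particle $0$ is to make $\lfloor\tau_q(t_q)/\sqrt m\rfloor$ round trips along $\gamma^q$ and its reverse, where
$$
\tau_q(t)=\int_{t_{q-1}}^t\frac{\sqrt{2e(Y,\dot Y)}}{2L_{\gamma^q}(Y)}\,\dd s .
$$
Between phases $q$ and $q+1$ we join the origin of $\gamma^q$ to that of $\gamma^{q+1}$ by a chain of chords that are clear for $Y(t_q)$. If two consecutive chords at this junction have the same direction, we insert between them a round trip along a clear chord not parallel to them. Such a chord exists: take the first piece of $(i,i,\mathbf e_1)$ or of $(i,i,\mathbf e_2)$. These connecting chains do not depend on $m$.

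Call the resulting sequence of chords $\gamma_1,\dots,\gamma_{n_*}$, so that $n_*=O(m^{-1/2})$. To each $\gamma_n$ we attach a time $\bar t_n$. It is $\tau_q^{-1}((l-1)\sqrt m)$ in the $l$-th round trip of phase $q$, and $t_q$ in the connecting chain after that phase. Let $\gamma_{n_*+1}$ be the reverse of $\gamma_{n_*}$, with the same attached time. The directions $\nu_n=\nu_{\gamma_n}(Y(\bar t_n))$ satisfy, for small $m$,
\begin{equation}\label{eq:turn}
|\nu_{n+1}-\nu_n|\ge c>0 .
\end{equation}

\medskip
\emph{Step 3: a family of broken trajectories.} Let $\mathcal B_n$ be the closed unit ball of $\nu_n^\perp$. Take $b\in\mathcal B=\prod_{n\le n_*}\mathcal B_n$, and set $b_{n_*+1}=0$. We define a motion in which the direction of particle $0$ is corrected by hand after each encounter.

Flight $n$, along $\gamma_n=(i,j,k)$, begins at a time $s_n$. Let $\omega_n$ be the direction of $x_j+k+\frac r2b_n-x_i$ at that time. For a suitable lift of $x_0$, the flight starts with
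\begin{equation}\label{eq:start}
|x_0-x_i-r\omega_n|\le r/100,\qquad v_0-v_i\in\R_+\omega_n .
\end{equation}
For $n=1$ we take $s_1=0$, the prescribed data for $X$, $x_0=x_i+r\omega_1$, and $v_0=v_i+\sqrt{2e/m}\;\omega_1$.

We follow \eqref{eq:sys} until $z=x_0-x_j-k$ has entered and left $B_r$. The exit time is $s_{n+1}$, and we call $\sigma_n$ the exit direction of $\dot z$. We then make the correction
\begin{equation}\label{eq:reset}
z\mapsto r\omega_{n+1}+\Pi(z-r\sigma_n),\qquad\dot z\mapsto|\dot z|\,\omega_{n+1},
\end{equation}
where $\Pi$ is the nearest-point projection onto $\overline B_{r/100}$. Only $x_0$, $v_0$ and $v_j$ are changed, and $mv_0+v_j/N$ is kept fixed. This restores \eqref{eq:start} for the next flight.

We claim that for small $m$ this motion is well defined, continuous in $b$, and close to $Y$ uniformly in $b$. Suppose inductively that
\begin{equation}\label{eq:boot}
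|s_l-\bar t_l|+\bigl|(X,\dot X)(s_l)-(Y,\dot Y)(\bar t_l)\bigr|\le\delta_0\qquad\text{for all }l\le n .
\end{equation}
Here $\delta_0$ is independent of $m$. It is chosen so small that, at time $s_n$, the identical particles are uniformly separated, $e$ is bounded below, the segment $\gamma_n$ is uniformly far from all lifted particles other than its endpoints, and its direction is within $1/100$ of $\nu_n$.

Each correction preserves the kinetic energy and changes the potential energy by $O(mr^{1-d})$. The total change is $O(\sqrt m\,r^{1-d})=O(r)$, so the total energy remains $E+o(1)$. Consequently
$$
v_0(s_n)=\sqrt{2e/m}\,\bigl(\nu_{\gamma_n}+o(1)\bigr).
$$
While particle $0$ is at distance at least $r/2$ from the others, its acceleration is $O(r^{1-d})$. In a time $O(\sqrt m)$ it thus deviates from a straight line by $o(r)$, and the other particles move by $O(\sqrt m)=o(r)$. Since $\gamma_n$ is clear, $z$ reaches $\pa B_r$. It does so with a direction within $1/50$ of $\nu_n$, along a ray passing within $r/50$ of $\frac r2b_n$. This ray meets $B_{3r/4}$, and it misses $B_{r/4}$ if $|b_n|=1$.

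Inside $B_r$, Lemma~\ref{lem:scat} applies with $\alpha=\eps^{-2}(N^{-1}+m)$. The term $F$ collects the forces of the other particles and the smooth part of $g$; we extend it by a constant after the exit time. Entry and exit are transversal, so the state at time $s_{n+1}$ depends continuously on $b$.

During the whole flight, $mv_0+v_j/N$ has derivative $-\na_jW+o(1)$, and $v_l/N$ has derivative $-\na_lW+o(1)$ for $l\ne0,j$. Also $m|v_0|=O(\sqrt m)$. Hence $(X,\dot X)$ varies by $O(\sqrt m)$ during the flight, and its increments are
\begin{equation}\label{eq:incr}
\begin{gathered}
\Delta s=\sqrt m\,L_{\gamma_n}/\sqrt{2e}+o(\sqrt m),\qquad\Delta X=\Delta s\,\dot X+o(\sqrt m),\\
\tfrac1N\Delta v_l=-\Delta s\,\na_lW+1_{\{l=j\}}\sqrt{2em}\,(\nu_{\gamma_n}-\nu_{\gamma_{n+1}})+o(\sqrt m),
\end{gathered}
\end{equation}
with right-hand sides evaluated at time $s_n$.

Consider a round trip of phase $q$ other than the last one. Up to $o(\sqrt m)$, it lasts $2\sqrt m\,L_{\gamma^q}/\sqrt{2e}$, and its two impulses add up to
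$$
2\sqrt{2em}\,\na L_{\gamma^q}=\frac{2\sqrt m\,L_{\gamma^q}}{\sqrt{2e}}\cdot2e\,\na\log L_{\gamma^q}.
$$
It therefore acts on $(t,X,\dot X)$ as an explicit Euler step for \eqref{eq:Y}, written in the time variable $\tau_q$, with step $\sqrt m$ and error $o(\sqrt m)$. The remaining flights are bounded in number, and each changes the state by $O(\sqrt m)$. By the discrete Gr\"onwall lemma, the left-hand side of \eqref{eq:boot} is $o(1)$ for all $l\le n+1$. This closes the induction.

We conclude that $s_{n_*+1}>T$, and that $(X,\dot X)\to(Y,\dot Y)$ uniformly on $[0,T]$ and in $b$. Moreover, uniformly in $n$ and $b$,
\begin{equation}\label{eq:bdry}
\omega_n(b)=\nu_n+o(1),\qquad\text{and}\qquad\sigma_n(b)=\nu_n+o(1)\ \text{ if }|b_n|=1 .
\end{equation}

\medskip
\emph{Step 4: removing the corrections.} We show that some $b\in\mathcal B$ satisfies
\begin{equation}\label{eq:match}
\sigma_n(b)=\omega_{n+1}(b)\qquad\text{for all }n\le n_* .
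\end{equation}
Let $\pi_n:\mathbb S^{d-1}\setminus\{\nu_n\}\to\nu_n^\perp$ be the stereographic projection from $\nu_n$. For $\lambda\in[0,1]$, let $b^{\lambda,n}$ be obtained from $b$ by multiplying all components except the $n$-th by $\lambda$. Put
$$
\Psi^\lambda_n(b)=\pi_n\sigma_n(b^{\lambda,n})-\pi_n\omega_{n+1}(\lambda b).
$$
The map $\Psi=(\Psi_n)_{n\le n_*}$ is continuous on the relatively open subset of $[0,1]\times\operatorname{int}\mathcal B$ where $\sigma_n(b^{\lambda,n})\ne\nu_n$ for all $n$. The equations $\sigma_n(b^{\lambda,n})=\omega_{n+1}(\lambda b)$ define a closed subset of $[0,1]\times\mathcal B$, which by \eqref{eq:turn} and \eqref{eq:bdry} lies in this open set. So the zero set of $\Psi$ is compact, and the Brouwer degree of $\Psi^\lambda$ at $0$ does not depend on $\lambda$. For $\lambda=0$ it is the product of the degrees of the maps $b_n\mapsto\Psi^0_n(b_n)$.

To compute one factor, we deform the data of Lemma~\ref{lem:scat}, which are continuous functions of $b_n$. We interpolate $F$ to $0$, the entry speed to $m^{-1/2}$, the entry direction to $\nu_n$, and the point of the ray closest to $\frac r2b_n$ to $\frac r2b_n$ itself. The lemma applies throughout, and gives $\sigma=\nu_n+o(1)$ when $|b_n|=1$. As before, the degree is unchanged.

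We arrive at the pure two-body problem with impact vector $\frac r2b_n$. For $b_n=0$ the particle is reflected, and $\pi_n\sigma=0$. For $b_n\ne0$ the motion lies in the plane spanned by $\nu_n$ and $b_n$, and $y=z\cdot b_n$ satisfies
$$
\ddot y=c|z|^{-d}y,\qquad y(0)>0,\qquad\dot y(0)=0,
$$
with $c>0$. Hence $\sigma\cdot b_n>0$, and $\pi_n\sigma$ is a positive multiple of $b_n$. On $\pa\mathcal B_n$ its norm tends to infinity as $m\to0$, whereas $\pi_n\omega_{n+1}(0)$ stays bounded. Each factor thus has degree $1$, and \eqref{eq:match} has a solution.

For this $b$, \eqref{eq:turn} and \eqref{eq:bdry} exclude the first alternative in \eqref{eq:alt}. So $|z-r\sigma_n|=o(r)$ at every exit, and every correction \eqref{eq:reset} is the identity. The motion is then an exact solution of \eqref{eq:sys}.

Finally, $I_N=O(mr^{1-d})$ outside the encounters, and in particular at $t=0$. The encounters last $o(1)$ in total, and during them $I_N$ is bounded, by conservation of energy and because $g$ is bounded below. This completes the proof.
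\end{proof}

\subsection{Smooth approximation of the subsolution}

Mollifying $u$ is not sufficient. The data are prepared for $u_0$, and the mollification error at time $0$ would be amplified by the exponential of a large Lipschitz norm. We remove this error by a gradient flow of the maximal strain, which requires little stress.

\begin{lem}\label{lem:smooth}
Let $u\in\mathcal S_1(u_0)$ and $\eta>0$. There are smooth solutions $(U_n,P_n,R_n)$ on $[0,T]\times\T^d$ of
\begin{equation}\label{eq:ER}
\pa_tU+U\cdot\na U+\na P=-\dv R,\qquad\dv U=0,\qquad R>0,
\end{equation}
such that $U_n(0)\to u_0$ in $L^2$, $\sup_n\int_0^T\|DU_n\|_\infty\dd t<\infty$, and for all $n$ and $t$,
\begin{equation}\label{eq:UR}
\|U_n(t)\|^2+\int\tr R_n(t)\,\dd x\le\|u_0\|^2+\eta,\qquad\|U_n(t)-u(t)\|_{H^{-1}}\le\eta .
\end{equation}
\end{lem}

\begin{proof}
Let $\beta\in(0,1)$. For $\delta>0$ and $\lambda=T/(T+\delta)$, the pair $u^\lambda=\lambda u(\lambda t)$, $R^\lambda=\lambda^2R(\lambda t)$ is a subsolution on $[0,T+\delta]$. Let $\varsigma$ be a nonnegative mollifier supported in $(-\delta,0)\times B_\delta$, and set
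$$
\bar U=u^\lambda*\varsigma,\qquad\bar R=(u^\lambda\otimes u^\lambda+R^\lambda)*\varsigma-\bar U\otimes\bar U\ge0 .
$$
These fields are smooth on $[0,T]\times\T^d$ and solve the equations in \eqref{eq:ER}. By \eqref{eq:defect}, $\|\bar U\|^2+\int\tr\bar R\le\|u_0\|^2$. As $\delta\to0$ we have $\bar U\to u$ in $C([0,T];H^{-1})$, and since $\|\bar U(0)\|\le\|u_0\|$, also $\bar U(0)\to u_0$ in $L^2$. Fix $\delta$ so that both errors are at most $\beta$, and let $w_0=u_0-\bar U(0)$.

Let $\mathcal V_n$ be the space of divergence-free trigonometric polynomials of degree at most $n$ in each variable. Let $\mathsf F$ be convolution with the corresponding Fej\'er kernel; it is self-adjoint and contracts $L^1$ and $L^2$. As $\mathcal V_n$ has finite dimension, there is $p\ge2$ such that $\|Dw\|_\infty\le2\|Dw\|_{L^p}$ on $\mathcal V_n$. Here the $L^p$ norm, and $|\cdot|$ below, use the Frobenius norm. For $w\in\mathcal V_n$ put
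$$
B=(1+|Dw|^2)^{1/2},\qquad S(w)=\|B\|_{L^p}^{1-p}B^{p-2}Dw .
$$
H\"older's inequality gives
$$
\|S(w)\|_{L^1}\le1,\qquad\int S(w):Dw\ \ge\ \|B\|_{L^p}-1\ \ge\ \max\bigl\{0,\tfrac12\|Dw\|_\infty-1\bigr\}.
$$
Let $\mathbb P$ be the Leray projector. In $\mathcal V_n$ we solve the smooth ordinary differential equation
$$
\pa_t\tilde w=\beta\,\mathbb P\dv\mathsf FS(w),\qquad w:=\mathsf F\tilde w,
$$
where $\tilde w(0)$ is the orthogonal projection of $w_0$ onto $\mathcal V_n$. Then $\frac12\frac{\dd}{\dd t}\|\tilde w\|^2=-\beta\int S(w):Dw$. So the solution is global, and
$$
\|w(t)\|\le\beta,\qquad\int_0^T\|Dw\|_\infty\,\dd t\le2T+\beta,\qquad w(0)=\mathsf Fw_0\to w_0\ \text{ as }n\to\infty .
$$
Now set $U_n=\bar U+w$ and
$$
M=-\beta\,\mathsf F^2S(w)-w\otimes\bar U-\bar U\otimes w-w\otimes w,\qquad R_n=\bar R+M+(\beta^2+|M|^2)^{1/2}\,\Id .
$$
These satisfy \eqref{eq:ER}, the multiple of the identity being absorbed in the pressure. We have $\|M\|_{L^1}\le C\beta$, with $C$ depending only on $\|u_0\|$. Hence \eqref{eq:UR} holds if $\beta$ was chosen small enough.
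\end{proof}

\subsection{Conclusion}

Fix $\eta\in(0,1)$. Let $(U,P,R)=(U_n,P_n,R_n)$ be given by Lemma~\ref{lem:smooth}, with $\int P=0$, and let $f=-\dv R$. Let $\bar X$ solve the forced system
\begin{equation}\label{eq:forced}
\ddot x_i=-\frac1{\eps^2N}\sum_{j\ne i}\na g(x_i-x_j)+f(t,x_i)-\bar f(t),\qquad\bar f=\int f\,\dd\rho_N,\qquad1\le i\le N,
\end{equation}
with the given well-prepared data. For now, $H_N$, $E_N$, $W_N$, $\rho_N$ and $J_N$ refer to \eqref{eq:forced}.

The added force is bounded. By Lemma~\ref{lem:coul}(a) and Gr\"onwall's lemma, $E_N(t)$ is therefore bounded uniformly in $N$ and $t$. In particular there are no collisions, and $\rho_N\to1$ and $\bar f\to0$ uniformly in time.

With $w_i=v_i-U(t,x_i)$, equations \eqref{eq:ER} and \eqref{eq:forced} give
$$
\frac{\dd}{\dd t}H_N[U]=-\frac1N\sum_iw_i\cdot DU(x_i)w_i-\mathcal F_N(U)+\frac1N\sum_iw_i\cdot\bigl(\na P(x_i)-\bar f\bigr).
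$$
The time integral of the last term is $o(1)$ as $N\to\infty$, uniformly on $[0,T]$. Indeed,
$$
\frac1N\sum_iw_i\cdot\na P(x_i)=\frac{\dd}{\dd t}\int P\,\dd\rho_N-\int(\pa_tP+U\cdot\na P)\,\dd\rho_N,
$$
and both integrands have zero mean. Lemma~\ref{lem:coul}(c) and Gr\"onwall's lemma now yield
$$
\limsup_{N\to\infty}\sup_{t\in[0,T]}H_N[U_n](t)\le\frac12\|u_0-U_n(0)\|^2\exp\Bigl(C_d\int_0^T\|DU_n\|_\infty\dd t\Bigr).
$$
By Lemma~\ref{lem:smooth}, the right-hand side tends to zero as $n\to\infty$. The norms $\|U_n(t)\|$ are bounded independently of $n$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:coul}(a),(b), we can thus fix $n$ so that, for all large $N$ and all $t$,
\begin{equation}\label{eq:close}
\bigl|2E_N(t)-\|U(t)\|^2\bigr|\le\eta,\qquad|W_N(t)|\le\eta,\qquad\|J_N(t)-U(t)\|_{(C^1)^*}\le\eta .
\end{equation}

Choose $E=\frac12\|u_0\|^2+2\eta$. By \eqref{eq:UR} and \eqref{eq:close},
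$$
2e(\bar X,\dot{\bar X})=2E-2E_N(t)\ge\int\tr R(t)\,\dd x+2\eta .
$$
On the other hand, for large $N$, Lemma~\ref{lem:cost}(b) gives
$$
\tfrac1N\ddot{\bar X}+\na W(\bar X)\in\Bigl(\int\tr R(t)\,\dd x+\eta\Bigr)K(\bar X).
$$
So Proposition~\ref{prop:steer} applies to $\bar X$, with an accuracy that we may choose after $N$. The initial value of $e$ tends to $2\eta$ as $N\to\infty$. Particle $0$ contributes $O(\sqrt{m_0})$ to the current, by conservation of energy.

Thus, for all $N\ge N(\eta)$ and all sufficiently small $m_0\le N^{-2}$, there is a solution of \eqref{eq:sys}, with the given data for the identical particles, such that
$$
m_0|v_0(0)|^2+I_N(0)+\int_0^T|W_N|\,\dd t+\sup_{t\in[0,T]}\|J_N(t)-u(t)\|_{(C^1)^*}\le C\eta,
$$
where $C$ depends only on $d$ and $T$. Letting $\eta$ tend to zero slowly with $N$ proves Theorem~\ref{thm:suf}. \qed

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor}}\label{sec:main}

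We use two preliminary facts.

\medskip
\noindent\emph{From weak to strong convergence.} For well-prepared solutions of \eqref{eq:sys} and continuous $\varphi$, Lemma~\ref{lem:coul}(b) gives, uniformly in $t$,
\begin{equation}\label{eq:expand}
H_N[\varphi]=E_N-\langle J_N,\varphi\rangle+\tfrac12\int|\varphi|^2\dd\rho_N=\tfrac12\|u_0\|^2-\langle J_N,\varphi\rangle+\tfrac12\|\varphi\|^2+o(1).
\end{equation}
Suppose that the system converges weakly to $u$ and that $\|u(t)\|=\|u_0\|$ for all $t$. Then $u\in C([0,T];L^2)$. Given $\delta>0$, choose a smooth divergence-free $\psi$ with $\sup_t\|u-\psi\|\le\delta$. By \eqref{eq:expand} and Lemma~\ref{lem:coul}(a),
$$
\sup_t\sum_im_i|v_i-\psi(t,x_i)|^2\le\delta^2+o(1).
$$
Hence $\sup_t|\langle J_N-u,\varphi\rangle|\le2\delta\sup_t\|\varphi\|+o(1)$ for every continuous $\varphi$. As $\delta$ is arbitrary, \eqref{eq:expand} gives strong convergence to $u$.

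\medskip
\noindent\emph{Weak--strong stability.} This is the argument of \cite{BDS}. Let $a\in C_w([0,T];L^2_\sigma)$ be a weak solution with constant energy and $Da\in L^1(0,T;L^\infty)$, and let $u\in\mathcal S_c(u_0)$. Then
\begin{equation}\label{eq:ws}
\|u(t)-a(t)\|^2+\bigl(\|u_0\|^2-\|u(t)\|^2\bigr)\le\|u_0-a(0)\|^2\exp\Bigl(2c\int_0^T\|Da\|_\infty\dd s\Bigr),
\end{equation}
and both terms on the left are nonnegative.

To see this, note that $a(t)\in H^1$ for a.e.\ $t$ by Korn's inequality. So $\pa_ta=-2\mathbb P(Da\,a)\in L^1(0,T;L^2)$, and $\langle a,Da\,a\rangle=0$ because the energy is constant. Test \eqref{eq:sub} with a spatial mollification of $a$ and pass to the limit. This gives
$$
\bigl|\langle u(t),a(t)\rangle-\langle u_0,a(0)\rangle\bigr|\le\int_0^t\|Da\|_\infty\bigl(\|u-a\|^2+\tr R(\T^d)\bigr)\dd s .
$$
The left-hand side of \eqref{eq:ws} equals $\|u_0\|^2-2\langle u(t),a(t)\rangle+\|a(0)\|^2$, so \eqref{eq:defect} and Gr\"onwall's lemma give \eqref{eq:ws}.

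\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (a) holds, then $u\in\mathcal S_1(u_0)$. Theorem~\ref{thm:suf} provides a negligible particle for which the system converges weakly to $u$, and the convergence is then strong.

If (b) holds, the choice $\varphi=0$ in \eqref{eq:strong} gives $\|u(t)\|=\|u_0\|$, and \eqref{eq:expand} gives weak convergence to $u$. By Theorem~\ref{thm:nec}, $u\in\mathcal S_{c_d}(u_0)$, and \eqref{eq:defect} forces $R=0$. This is (a).

If in addition $Du\in L^1(0,T;L^\infty)$, then $\mathcal S_{c_d}(u_0)=\{u\}$ by \eqref{eq:ws}. By Theorem~\ref{thm:nec}, every well-prepared sequence converges weakly, hence strongly, to $u$. This includes the case $m_0=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $c_2=1$, the condition $\mathcal S_1(u_0)=\{u\}$ is sufficient by the argument just given. If $\mathcal S_1(u_0)$ contains another element, Theorem~\ref{thm:suf} applied to the data of Section~\ref{sec:data} gives well-prepared solutions that do not converge to $u$.

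For smooth $a_0\in L^2_\sigma$, let $a$ be the global smooth planar Euler solution, and let $\Lambda(a_0)$ be the exponential in \eqref{eq:ws} with $c=1$. The set
$$
\mathcal G=\bigcap_{l\ge1}\ \bigcup_{a_0\text{ smooth}}\bigl\{u_0\in L^2_\sigma:\ \Lambda(a_0)\|u_0-a_0\|^2<1/l\bigr\}
$$
is a dense $G_\delta$. Let $u_0\in\mathcal G$. The set $\mathcal S_1(u_0)$ is nonempty by Theorem~\ref{thm:nec}. By \eqref{eq:ws}, for every $l$ and at every time, any two of its elements are within $2/\sqrt l$ of each other in $L^2$, and each satisfies $\|u_0\|^2-\|u(t)\|^2\le1/l$. It therefore consists of a single weak solution with constant energy.
\end{proof}

\end{document}
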